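\documentclass[12pt,leqno]{article}

\usepackage{amsthm}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{pr}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\sm}{\smallsetminus}
\newcommand{\PP}{{\mathbf P}}
\newcommand{\Aa}{{\mathbf A}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cG}{{\cal G}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cV}{{\cal V}}
\newcommand{\cW}{{\cal W}}
\newcommand{\cK}{{\cal K}}
\newcommand{\cB}{{\cal B}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{A Hodge index theorem for the characteristic cycle\\
of a simple perverse sheaf with finite coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We prove that the polar degrees of the characteristic cycle of a simple
perverse sheaf on a projective space in characteristic $0$ are
log-concave, for coefficients in any finite field. The main tool is a
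Bogomolov--Gieseker inequality for local systems with coefficients of
arbitrary characteristic.
\end{abstract}

The characteristic cycle of a perverse sheaf is an effective cycle on the
cotangent bundle \cite{KS}, \cite{CC}. Its compatibility with proper
push-forward is classical in characteristic $0$. In characteristic $p$ it
was conjectured by Saito \cite{prop}, and proved in \cite{cond} under
assumptions on projectivity and dimension and in \cite{Abe} up to
$p$-torsion. Such formulas are additive in the sheaf. They do not
distinguish a simple perverse sheaf from a direct sum, and they leave open
how large the cycle of a simple one can be.

We show in Theorem \ref{thmmain} that on a projective space this cycle
satisfies the Hodge index inequalities, however many components it has.
The coefficients may be finite, so that neither Hodge theory nor weights
are available. As a consequence, the Betti numbers of an irreducible local
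system are bounded in terms of its rank and its conductor on one line
(Corollary \ref{corBetti}).

The proof goes as follows. Linear sections, the Radon transform and a
push-forward twisted by a Kummer sheaf reduce every inequality to one for
an irreducible local system on a plane. This follows from a
Bogomolov--Gieseker inequality, Theorem \ref{thmBG}. On a covering which
trivializes the local system, the latter becomes a Hodge index theorem for
divisors whose coefficients are filtrations of a finite vector space,
Theorem \ref{thmHI}. We prove it using harmonic maps to buildings.

The method is transcendental. In characteristic $p$ we obtain the
inequalities only for tame sheaves and for $p$ large in terms of the
degrees of the defining equations (Corollary \ref{corp}). We do not prove
them for wildly ramified sheaves.

\medskip

Except where we say otherwise, varieties are defined over ${\mathbf C}$
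and sheaves are sheaves of vector spaces over a perfect field $\Lambda$
for the classical topology. For finite $\Lambda$, the comparison theorem
gives the same statements for \'etale sheaves over every algebraically
closed field of characteristic $0$. The sign of the characteristic cycle
$CC\cF$ is chosen as in \cite{CC}, so that it is effective for perverse
$\cF$. It depends only on the function $x\mapsto\chi(\cF_x)$. Hence the
index formula and the functorial properties in \cite[Chapter IX]{KS} hold
for every $\Lambda$.

Let $\PP=\PP^n$, let $\PP^\vee$ be the dual space and let
$Q\subset\PP\times\PP^\vee$ be the incidence variety. We identify $Q$ with
$\PP(T^*\PP)$ and with $\PP(T^*\PP^\vee)$, and write $h$ and $h^\vee$ for
the two hyperplane classes on it. Let $\cF$ be a constructible complex on
$\PP$ and write $CC\cF=m[T^*_\PP\PP]+\sum_am_aC_a$, where no $C_a$ is the
$0$-section. The {\em polar degrees} of $\cF$ are
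\begin{equation}
\delta_0(\cF)=m,\qquad
\delta_i(\cF)=\sum_am_a\deg\bigl(h^{n-i}(h^\vee)^{i-1}\cdot[\PP(C_a)]\bigr)
\quad(1\leq i\leq n).
\end{equation}
If $\cF$ is perverse, they are non-negative, and $\delta_i(\cF)\neq0$
implies that the support of $\cF$ has dimension at least $n-i$. The number
$\delta_0$ is the generic rank, and $\delta_1$ is the sum of the Artin
conductors on a general line.

\begin{thm}\label{thmmain}
Let $\cF$ be a simple perverse sheaf on $\PP^n$, $n\geq2$, and put
$\delta_i=\delta_i(\cF)$.

{\rm 1.} The set of $i$ with $\delta_i\neq0$ is an interval, and for
$0<i<n$ we have
\begin{equation}
\delta_{i-1}\delta_{i+1}\leq\delta_i^2.
\label{eqlc}
\end{equation}

{\rm 2.} For $i=1$, we have the stronger inequality
$\delta_0(\delta_1+\delta_2)\leq\delta_1^2$.
\end{thm}

When $CC\cF$ is irreducible, (\ref{eqlc}) is the Khovanskii--Teissier
inequality \cite[Section 1.6]{Laz}; see also \cite{Huh}. That inequality
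does not pass to sums. On $\PP^2$, the direct sum of $\Lambda[2]$ and a
skyscraper sheaf of rank $1$ has polar degrees $1,0,1$. The theorem
applies to simple perverse sheaves on any projective variety through a
closed immersion.

\begin{lm}\label{lmchi}
Let $\cF$ be a constructible complex on $\PP^n$. Let $\PP^i$ denote a
general linear subspace of dimension $i$, empty for $i<0$. Then, for
$0\leq i\leq n$,
\begin{equation}
(-1)^{n-i}\delta_i(\cF)=
\chi(\PP^i,\cF)-2\chi(\PP^{i-1},\cF)+\chi(\PP^{i-2},\cF).
\label{eqchi}
\end{equation}
In particular, $\delta_i(\cF|_{\PP^{n-1}}[-1])=\delta_i(\cF)$ for $i<n$.
\end{lm}

\begin{proof}
Let $T$ be the projective completion of the vector bundle $T^*\PP$. By the
index formula and the formula for transversal pull-back, $\chi(\PP^i,\cF)$
is, up to a fixed sign, the intersection number in $T$ of the closures of
$CC\cF$ and of the conormal bundle of $\PP^i$. So both sides of
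(\ref{eqchi}) are linear functions of the class of $CC\cF$ in $CH_n(T)$,
a group of rank $n+1$. For $\cF=\Lambda_{\PP^j}[j]$, both sides equal
$(-1)^j$ if $i=n-j$ and vanish otherwise. These $n+1$ classes are
therefore independent, and the equality follows.
\end{proof}

Let $\bar K(\PP)$ be the Grothendieck group of constructible complexes on
$\PP$ modulo the class of the constant sheaf. The non-constant simple
perverse sheaves form a basis of it. The Radon transform is
$R\cF=Rp^\vee_*p^*\cF[n-1]$, where $p\colon Q\to\PP$ and
$p^\vee\colon Q\to\PP^\vee$ are the projections. The next lemma is well
known, its second part being due to Brylinski \cite{Br}. We recall why it
holds for all coefficients.

\begin{lm}\label{lmR}
{\rm 1.} Let $\cF$ be a simple perverse sheaf on a smooth variety $X$, and
let $f\colon X\to\PP^m$ be a morphism such that the image of the support
of $\cF$ has dimension at least $2$. Then $\cF|_{f^{-1}(H)}[-1]$ is a
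simple perverse sheaf for a general hyperplane $H$.

{\rm 2.} Let $n\geq2$. The Radon transform induces an isomorphism
$\bar K(\PP)\to\bar K(\PP^\vee)$ which restricts to a bijection
$\cF\mapsto\cF^\vee$ of the non-constant simple perverse sheaves. The
cycles on $Q$ defined by $CC\cF$ and $CC\cF^\vee$ are equal. In
particular, $\delta_i(\cF^\vee)=\delta_{n+1-i}(\cF)$ for $1\leq i\leq n$.
\end{lm}

\begin{proof}
1. The sheaf $\cF$ is the intermediate extension of an irreducible local
system on a smooth connected stratum $S$. For general $H$, the divisor
$f^{-1}(H)$ is transversal to a Whitney stratification, so the restriction
is again an intermediate extension. By \cite[Theorem 1.1]{FL}, the variety
$S\cap f^{-1}(H)$ is connected and its fundamental group maps onto that of
$S$.

2. The complement of $Q$ in $\PP\times\PP^\vee$ is affine over $\PP^\vee$.
By Artin's vanishing theorem and duality, ${}^p{\cal H}^qR\cF$ is constant
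for perverse $\cF$ and $q\neq0$. The fibers of
$Q\times_{\PP^\vee}Q\to\PP\times\PP$ are $\PP^{n-1}$ over the diagonal and
$\PP^{n-2}$ elsewhere. So the composition of the two Radon transforms is
the identity up to complexes with constant cohomology sheaves. Thus
${}^p{\cal H}^0R$ is an equivalence between the categories of perverse
sheaves modulo constant ones. The equality of cycles follows from the
formulas for smooth pull-back and proper push-forward; see
\cite[Corollary 7.12]{CC}.
\end{proof}

We turn to filtrations. Let $V$ be a $\Lambda$-vector space of dimension
$r$. A basis $e_1,\dots,e_r$ and real weights $a_1,\dots,a_r$ define a
filtration by $F^tV=\langle e_k\mid a_k\geq t\rangle$. Let $\cB(V)$ be the
set of all such filtrations. Those defined by a fixed basis form an
{\em apartment}, a copy of ${\mathbf R}^r$. Any two flags are split by a
common basis, so any two filtrations lie in one apartment. The trace, the
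scalar product and the distance
$$
\tr F=\sum a_k,\qquad
\langle F,F'\rangle=\sum a_ka'_k,\qquad
d(F,F')=\Bigl(\sum(a_k-a_k')^2\Bigr)^{1/2}
$$
do not depend on the apartment. We put $|F|=d(F,0)$.

For a subspace $W$, let $1_W$ be the filtration with weight $1$ on $W$ and
weight $0$ on $V/W$. We have $\langle1_W,1_{W'}\rangle=\dim W\cap W'$.
Every filtration can be written as
\begin{equation}
F=\sum_{a=1}^st_a1_{W_a},\qquad
0=W_0\subsetneq W_1\subsetneq\dots\subsetneq W_s=V,\qquad
t_1,\dots,t_{s-1}\geq0.
\label{eqflag}
\end{equation}
We call filtrations {\em compatible} if they can be written in this way
with the same flag. Non-negative linear combinations of compatible
filtrations are well defined, and each function $\langle F',-\rangle$ is
linear on them.

The metric space $\cB(V)$ is the product of the line ${\mathbf R}\cdot1_V$
and the space $\cB^0(V)$ of filtrations of trace $0$. It is a ${\rm
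CAT}(0)$ space in which the apartments are convex \cite{Co}. The space
$\cB^0(V)$ is the cone over the Tits building of $V$. If $\Lambda$ is
finite, each ball around $0$ in $\cB^0(V)$ becomes after rescaling a ball
around a vertex in the locally finite Bruhat--Tits building of
$SL_r(\Lambda((t)))$.

\begin{thm}\label{thmHI}
Let $Y$ be a connected smooth projective surface, $H$ an ample divisor and
$D=\bigcup_iD_i$ a divisor with simple normal crossings. Let $V$ be a
vector space of finite dimension over a finite field $\Lambda$, and let
$F_i\in\cB(V)$. For a subspace $W\subset V$, put
$$
\mu(W)=\sum_i(D_i\cdot H)\,\langle F_i,1_W\rangle.
$$
If $\mu(V)=0$ and $\mu(W)\leq0$ for every $W$, then
\begin{equation}
\sum_{i,j}\langle F_i,F_j\rangle\,(D_i\cdot D_j)\leq0.
\label{eqHI}
\end{equation}
\end{thm}

For $\dim V=1$ this is the Hodge index theorem. In general, we construct a
harmonic map $Y\sm D\to\cB^0(V)$ with a logarithmic pole of residue $F_i$
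along $D_i$, and apply the Bochner formula of Siu and Sampson in the form
given by Gromov and Schoen \cite{GS}. Harmonic maps of logarithmic growth
to buildings were used for unbounded representations in \cite{JZ} and
\cite{BDDM}. There the poles are prescribed by the monodromy, and the
Bochner formula shows that the map is pluriharmonic. Here the poles are
arbitrary, and the formula has a boundary term, which is the left hand
side of (\ref{eqHI}).

Until the end of the proof of Theorem \ref{thmHI}, the field $\Lambda$ is
finite. A map from a Riemannian manifold to $\cB^0(V)$ is {\em harmonic}
if it locally minimizes the energy. We use the following results of
\cite{GS}. The first three are in Sections 1--5 there, and the last is
Theorem 6.4.

\smallskip
(H1) On a compact connected domain with non-empty smooth boundary, every
bounded map of finite energy has the same boundary values as some bounded
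energy minimizing map.

(H2) A harmonic map is locally Lipschitz. Its Lipschitz constant on a ball
is bounded in terms of its energy on a larger ball.

(H3) If $v$ and $v'$ are harmonic, then $d(v,v')$ is subharmonic. The
Laplacian of $|v|^2$ is at least $2|\nabla v|^2$ as a distribution.

(H4) Call a point regular for a harmonic map $v$ if a neighborhood of it
is mapped into a Euclidean flat. The set $S$ of the other points is closed
of Hausdorff codimension at least $2$. Near any compact set, there are
Lipschitz functions $0\leq\psi_\nu\leq1$, vanishing near $S$ and tending
to $1$ outside $S$, such that
$\int|\nabla\nabla v|\,|\nabla\psi_\nu|\to0$.
\smallskip

Put $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$. Let $v$ be a
harmonic map on a K\"ahler surface with K\"ahler form $\omega$. Near a
regular point, let $v_k$ be the components of $v$ in orthonormal
coordinates of a flat, and put
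$$
\eta(v)=\sum_kd^cv_k\wedge dd^cv_k,\qquad
\kappa(v)=\sum_kdd^cv_k\wedge dd^cv_k.
$$
Two choices of coordinates differ by an isometry between the affine hulls
of the image, so these forms are well defined on the regular set. Since
$dd^cv_k\wedge\omega=0$, we have $\kappa(v)=-\beta^2\omega^2$, where
$\beta$ is a fixed positive multiple of $(\sum_k|dd^cv_k|^2)^{1/2}$.

\begin{lm}\label{lmharm}
Let $M$ be a K\"ahler surface, not necessarily compact. We consider maps
to $\cB^0(V)$.

{\rm 1.} A locally bounded sequence of harmonic maps on $M$ has a
subsequence converging locally uniformly to a harmonic map.

{\rm 2.} A bounded harmonic map on the complement of a curve $D\subset M$
extends to a harmonic map on $M$.

{\rm 3.} For a harmonic map $v$ on $M$, the forms $\eta(v)$ and
$\kappa(v)$ are locally integrable, and $d\eta(v)=\kappa(v)$ as currents.
\end{lm}

\begin{proof}
1. By (H3) the energies are locally bounded, so by (H2) a subsequence
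$v_\nu$ converges locally uniformly to a locally Lipschitz map $v$. On a
ball, let $v'$ be a minimizer with the boundary values of $v$. The maximum
principle for $d(v_\nu,v')$ gives $v=v'$.

2. A curve is a polar set, so bounded subharmonic functions extend across
$D$. Applied to $|v|^2$, this shows by (H3) that $v$ has finite energy on
a ball $B$ around a given point of $D$. Let $v'$ be a minimizer on $B$
with the same boundary values. The function $d(v,v')$ is bounded and
subharmonic on $B\sm D$, hence on $B$, and has boundary value $0$. So it
vanishes.

3. By (H2), locally $|\eta(v)|\leq C\beta$. For a test function $\varphi$,
Stokes' formula on the regular set and (H4) give
\begin{equation}
\int\varphi\psi_\nu\,\kappa(v)=-\int\psi_\nu\,d\varphi\wedge\eta(v)+o(1).
\label{eqSt}
\end{equation}
Replace $\varphi$ by $\varphi^2$ and put
$A_\nu=\int\varphi^2\psi_\nu\beta^2\omega^2$. The Cauchy--Schwarz
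inequality gives $A_\nu\leq C'A_\nu^{1/2}+o(1)$. By Fatou's lemma, $\beta$
is locally square integrable. We may then pass to the limit in
(\ref{eqSt}) by dominated convergence.
\end{proof}

In the situation of Theorem \ref{thmHI}, we consider the following
condition.

\smallskip
$(*)$ We have $\dim V\geq2$ and $\tr F_i=0$ for all $i$. We have
$\mu(W)<0$ for $0\neq W\neq V$. The filtrations $F_i$ and $F_j$ are
compatible whenever $D_i$ meets $D_j$.
\smallskip

Assume $(*)$, and fix a K\"ahler form $\omega$ in the class of $H$. Choose
smooth functions $g_i\geq0$ on $Y\sm D_i$ such that $g_i+\log|z|^2$ is
smooth for every local equation $z$ of $D_i$. Then
$$
dd^cg_i=\theta_i-[D_i]
$$
as currents, where $\theta_i$ is a smooth closed form in the class of
$D_i$. We take the support of $g_i$ so close to $D_i$ that no three
supports meet, and that two meet only if the corresponding curves do. Then
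$$
u_0=\sum_ig_iF_i\colon Y\sm D\to\cB^0(V)
$$
is well defined. Locally it is a smooth map to an apartment.

\begin{lm}\label{lmex}
Under $(*)$, there is a harmonic map $u\colon Y\sm D\to\cB^0(V)$ such that
$d(u,u_0)$ is bounded.
\end{lm}

As in the existence proofs for Hermitian--Einstein metrics \cite{UY},
\cite{Si}, we show that a failure of the uniform bound produces a
destabilizing filtration.

\begin{proof}
Define $\Delta$ by $dd^cf\wedge\omega=(\Delta f)\,\omega^2$. It is a
positive multiple of the Laplacian. We integrate functions against
$\omega^2$. Computed in apartments, $\Delta u_0$ is bounded, say
$|\Delta u_0|\leq C_0$.

Exhaust $Y\sm D$ by relatively compact open sets $\Omega_\nu$, $\nu\geq1$,
with smooth boundary. Let $u_\nu$ be a minimizer on $\Omega_\nu$ with the
boundary values of $u_0$. Put $f_\nu=d(u_\nu,u_0)$ on $\Omega_\nu$ and
$f_\nu=0$ elsewhere. We claim that
\begin{equation}
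\Delta f_\nu\geq-C_0\quad\text{on $Y$.}
\label{eqsub}
\end{equation}
Let $B\Subset\Omega_\nu$ be a ball which $u_0$ maps to an apartment. Let
$w$ be the harmonic map from $B$ to this apartment with the boundary
values of $u_0$, and let $\tau$ solve $\Delta\tau=-1$ with boundary value
$0$. The maximum principle gives $|u_0-w|\leq C_0\tau$. Hence
$f_\nu-C_0\tau\leq d(u_\nu,w)$. The right hand side is subharmonic and
equals $f_\nu$ on the boundary of $B$. As this holds for all small balls,
we get (\ref{eqsub}) on $\Omega_\nu$. To get it on $Y$, test against
$\varphi\min(1,f_\nu/\epsilon)$ for a smooth $\varphi\geq0$, and let
$\epsilon\to0$.

By Lemma \ref{lmharm}.1, it suffices to show that $M_\nu=\sup f_\nu$ is
bounded. Suppose that $M_\nu\to\infty$ along a subsequence. By
(\ref{eqsub}) and Green's formula, $M_\nu$ exceeds the mean of $f_\nu$ by
a bounded amount. Thus $f_\nu/M_\nu\to1$ in $L^1(Y)$. A subsequence of the
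harmonic maps $u_\nu/M_\nu$ converges locally uniformly on $Y\sm D$ to a
harmonic map, whose norm is then identically $1$. By (H3), this limit is a
constant $F\in\cB^0(V)$ with $|F|=1$. It follows that
$$
f_\nu-|u_\nu|
=\frac{|u_0|^2-2\langle u_\nu,u_0\rangle}{f_\nu+|u_\nu|}
\ \longrightarrow\
-\langle F,u_0\rangle=-\sum_i\langle F,F_i\rangle g_i
$$
locally uniformly on $Y\sm D$.

Let $\varphi\colon Y\to[0,1]$ be smooth and equal to $1$ near $D$. By
(\ref{eqsub}) we have $\int f_\nu\Delta\varphi\geq-C_0\int\varphi$. Since
$|u_\nu|$ is subharmonic, we have $\int|u_\nu|\Delta(1-\varphi)\geq0$ for
large $\nu$. Adding the two and passing to the limit, we obtain
$$
\sum_i\langle F,F_i\rangle
\Bigl((D_i\cdot H)-\int_Y\varphi\,\theta_i\wedge\omega\Bigr)
\geq-C_0\int\varphi.
$$
Shrinking the support of $\varphi$ to $D$ gives
$\sum_i(D_i\cdot H)\langle F,F_i\rangle\geq0$. If we write $F$ as in
(\ref{eqflag}), this sum is $\sum_{a<s}t_a\mu(W_a)$. It is negative by
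$(*)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{thmHI}}]
We first reduce to the case where $(*)$ holds. Put $r=\dim V$ and
$c_1=\sum_i(\tr F_i)D_i$. Since $c_1\cdot H=\mu(V)=0$, we have
$c_1^2\leq0$. Replacing $F_i$ by $F_i-(\tr F_i/r)1_V$ does not change
$\mu$ and subtracts $c_1^2/r$ from the left hand side of (\ref{eqHI}). So
we may assume $\tr F_i=0$ and $r\geq2$.

For each line $L\subset V$, add to $D$ a general member of a fixed very
ample system $|mH|$, with the filtration $\epsilon(1_L-1_V/r)$ for some
$\epsilon>0$. If $\Lambda$ has $q$ elements and $\dim W=w$, this adds to
$\mu(W)$ a positive multiple of $(q^w-1)-\frac wr(q^r-1)$. This number is
negative for $0<w<r$. As we may let $\epsilon\to0$ at the end, we may
assume that the inequalities for $\mu$ are strict. There are finitely many
of them, so we may also assume that all weights are rational.

Let $x\in D_i\cap D_j$ and fix an apartment containing $F_i$ and $F_j$.
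Blow up $x$ and give the exceptional curve the filtration $F_i+F_j$. This
does not change the left hand side of (\ref{eqHI}). By further such
blow-ups we obtain a chain of curves with filtrations $aF_i+bF_j$, where
$(a,b)$ runs over the primitive vectors of any given regular subdivision
of the positive quadrant. Take a subdivision containing the finitely many
rays at which the order of two weights of $aF_i+bF_j$ changes. Then
adjacent curves have compatible filtrations. We do this at every crossing,
and replace $H$ by an ample ${\mathbf Q}$-divisor close to its pull-back.
Now $(*)$ holds.

Let $u$ be the map given by Lemma \ref{lmex}. We describe it near a point
$y\in D$. Let $J$ be the set of $i$ with $y\in D_i$. The subspaces
occurring in the $F_i$ for $i\in J$ form a flag
$0=W_0\subsetneq\dots\subsetneq W_s=V$. Put $V_a=W_a/W_{a-1}$ and
$r_a=\dim V_a$, and let $\lambda_{ia}$ be the unique weight of $F_i$ on
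$V_a$. Near $y$, the map $u$ stays at bounded distance from
$\sum_{i\in J}g_iF_i$. The gaps between the consecutive weights
$\sum_{i\in J}\lambda_{ia}g_i$ of the latter tend to infinity at $y$.
Comparing weights in a common apartment, we see that on $B\sm D$, for a
small ball $B$ around $y$, every $W_a$ is a step of the filtration $u$.

The filtrations having every $W_a$ as a step form an open subset of
$\cB(V)$. Passage to the graded pieces maps it isometrically onto an open
subset of $\prod_a\cB(V_a)$. So on $B\sm D$ we can write
$$
u=(\phi_a1_{V_a}+v_a)_a,
$$
with harmonic functions $\phi_a$ and harmonic maps $v_a$ to $\cB^0(V_a)$.
The maps $v_a$ are bounded, so they extend to $B$ by Lemma \ref{lmharm}.2.
The function $\phi_a-\sum_{i\in J}\lambda_{ia}g_i$ is bounded and its
Laplacian on $B\sm D$ extends smoothly to $B$. So the function itself
extends smoothly. Hence, as currents on $B$,
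$$
dd^c\phi_a=\alpha_a-\sum_{i\in J}\lambda_{ia}[D_i]
$$
with smooth closed forms $\alpha_a$. Almost everywhere on $B$ we have
$$
\eta(u)=\sum_a\bigl(r_a\,d^c\phi_a\wedge\alpha_a+\eta(v_a)\bigr),\qquad
\kappa(u)=\sum_a\bigl(r_a\,\alpha_a\wedge\alpha_a+\kappa(v_a)\bigr).
$$
By Lemma \ref{lmharm}.3 for the $v_a$, these forms are locally integrable
on $B$ and
\begin{equation}
d\eta(u)=\kappa(u)-\sum_{i\in J}[D_i]\wedge\sum_ar_a\lambda_{ia}\alpha_a.
\label{eqres}
\end{equation}

For $i,j\in J$ we have $\langle F_i,u\rangle=\sum_ar_a\lambda_{ia}\phi_a$
and $\langle F_i,F_j\rangle=\sum_ar_a\lambda_{ia}\lambda_{ja}$. Therefore
the function
$$
\rho_i=\langle F_i,u\rangle-\sum_j\langle F_i,F_j\rangle g_j,
$$
where $j$ now runs over all components, extends smoothly to a neighborhood
of $D_i$. The inner sum in (\ref{eqres}) equals
$dd^c\rho_i+\sum_j\langle F_i,F_j\rangle\theta_j$. Together with Lemma
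\ref{lmharm}.3 on $Y\sm D$, this gives the equality
$$
d\eta(u)=\kappa(u)-\sum_i[D_i]\wedge
\Bigl(dd^c\rho_i+\sum_j\langle F_i,F_j\rangle\theta_j\Bigr)
$$
of currents on $Y$. Evaluating on the function $1$, we obtain
$$
\sum_{i,j}\langle F_i,F_j\rangle(D_i\cdot D_j)=\int_Y\kappa(u)\leq0,
$$
as required.
\end{proof}

Now let $\Lambda$ be any perfect field again. Let $X$ be a connected
smooth projective surface, $D=\bigcup_iD_i$ a divisor with simple normal
crossings and $\cV$ a local system on $X\sm D$. A {\em filtration along}
$D_i$ is a filtration $F_i$ of $\cV|_{T_i\sm D}$ by local subsystems,
indexed by ${\mathbf R}$, where $T_i$ is a tubular neighborhood of $D_i$.
For $x\in D_i\cap D_j$, let $\langle F_i,F_j\rangle_x$ be the scalar
product in a stalk near $x$. Given a filtration along each $D_i$, we put
$$
c_1=\sum_i(\tr F_i)D_i,\qquad
I=\sum_i|F_i|^2D_i^2+\sum_{i\neq j}\ \sum_{x\in D_i\cap D_j}
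\langle F_i,F_j\rangle_x.
$$

\begin{thm}\label{thmBG}
If $\cV$ is absolutely irreducible of rank $r$, then $rI\leq c_1^2$.
\end{thm}

For $\Lambda={\mathbf C}$, this is a case of Mochizuki's
Bogomolov--Gieseker inequality for filtered local systems \cite{Mo}, which
is proved using Hermitian metrics.

\begin{proof}
The data consist of a representation of a finitely generated group and of
finitely many subspaces, each stable under a finitely generated subgroup.
The two sides depend only on the weights and on the dimensions of finitely
many intersections of translates of these subspaces. Everything is defined
over a finitely generated subring of $\Lambda$. Reduction modulo a
suitable maximal ideal preserves these dimensions and absolute
irreducibility. So we may assume that $\Lambda$ is finite. As before we
may assume $\tr F_i=0$, and we must show $I\leq0$.

By Kawamata's covering lemma \cite[Theorem 1-1-1]{KMM}, followed by an
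\'etale covering, there is a finite Galois covering $\pi\colon Y\to X$
such that $Y$ is smooth and connected, $\pi^{-1}(D)$ has simple normal
crossings, and $\pi^*\cV$ is constant. The Galois group acts irreducibly
on its fiber $V$. For a component $E$ of $\pi^*D_i$ of multiplicity $e$,
let $F_E\in\cB^0(V)$ be $e$ times the pull-back of $F_i$. The projection
formula, applied to $D_i^2$ and at each crossing, gives
$$
\sum_{E,E'}\langle F_E,F_{E'}\rangle(E\cdot E')=\deg\pi\cdot I.
$$

Define $\mu$ by the $F_E$ and by the pull-back of an ample divisor on $X$.
It is invariant under the Galois group, and $\mu(0)=\mu(V)=0$. By
(\ref{eqflag}) it satisfies
$\mu(W+W')+\mu(W\cap W')\geq\mu(W)+\mu(W')$. So the subspaces at which
$\mu$ is maximal are closed under sums. The largest of them is invariant,
hence is $0$ or $V$. Thus $\mu\leq0$, and Theorem \ref{thmHI} applies.
\end{proof}

Theorem \ref{thmHI} is not a formal consequence of the Hodge index
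theorem, since it fails in characteristic $p$. Let $Y$ be the blow-up of
the projective plane over ${\mathbf F}_q$ at its rational points, and let
$V={\mathbf F}_q^3$. Give the exceptional curve over a point $P$ the
filtration $x(1_P-\frac131_V)$, and the strict transform of a rational
line $L$ the filtration $1_L-\frac231_V$. The hypothesis on $\mu$ holds
for an invariant $H$, by the argument just given. The left hand side of
(\ref{eqHI}) is $\frac23(q^2+q+1)(x-1)(q-x)$, which is positive for
$1<x<q$.

We next apply Theorem \ref{thmBG} to the affine plane. No assumption is
made along the line at infinity.

\begin{pr}\label{prplane}
Assume that $\Lambda$ is algebraically closed. Let $\cG$ be a simple
perverse sheaf on $\Aa^2$ of generic rank $r>0$, and let
$\Aa^1\subset\Aa^2$ be a general line. Then
\begin{equation}
r\cdot\chi_c(\Aa^2,\cG)\leq\chi_c(\Aa^1,\cG)^2.
\label{eqplane}
\end{equation}
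\end{pr}

\begin{proof}
We have $\cG=j_{!*}\cL[2]$ for an irreducible local system $\cL$ on the
complement $j\colon U\to\Aa^2$ of a reduced curve $Z$. We may assume that
$Z$ is not empty. Choose general linear coordinates $(t,z)$. The common
point at infinity $o$ of the lines $t={\rm const}$ is not in the closure
of $Z$. Each point $x$ at which $t\colon Z\to\Aa^1$ is not \'etale is of
one of the following two types.

\smallskip
(a) It is a singular point of $Z$, and the line $t=t(x)$ is not in the
tangent cone.

(b) It is a smooth point of $Z$, and this line is simply tangent to $Z$.
\smallskip

The {\em drop} at a point $x\in Z$ is $w_x=r-\dim(j_*\cL)_x$. Let $c$ be
the sum of the drops on a general line. For $x$ of type (a) or (b), let
$a_x$ be the sum of the drops at the points of a nearby fiber of $t$ which
tend to $x$. For type (b) we have $a_x=2w_x$. Put $S=\sum_x(a_x-w_x)$.

We have ${\cal H}^{-2}\cG=j_*\cL$. The only other cohomology sheaf is
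${\cal H}^{-1}\cG$, and it has finite support. Computing Euler
characteristics along the fibers of $t$, we get
$$
\chi_c(\Aa^1,\cG)=r-c,\qquad
\chi_c(\Aa^2,\cG)\leq\chi_c(\Aa^2,j_*\cL)=r-c+S.
$$
So it suffices to prove
\begin{equation}
r(c+S)\leq c^2.
\label{eqcS}
\end{equation}

Let $B\to\PP^1$ be a finite morphism of degree $N$ from a connected smooth
projective curve, over which the equation of $Z$ splits as
$\prod_k(z-z_k)$. Let $X_0\to B$ be the base change of the ruled surface
obtained by blowing up $o\in\PP^2$, and let $H$ be the pull-back of the
class of a line. The $z_k$ are sections of the pull-back of
${\cal O}(1)$. They define sections of $X_0\to B$ linearly equivalent to
$H$, and $H^2=N$.

Blow up a point lying on at least two of these sections, and repeat this
with the strict transforms until they are disjoint. Let $X$ be the
resulting surface and $\sigma_k\subset X$ the strict transforms. For each
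center $y$, let $E_y$ be the total transform in $X$ of its exceptional
curve, and let $J_y$ be the set of $k$ such that the $k$-th section passes
through $y$. We have
$$
E_y^2=-1,\qquad E_y\cdot E_{y'}=0\ \ (y\neq y'),\qquad
\sigma_k^2=N-\#\{y\mid k\in J_y\}.
$$
Further, $\sigma_k\cdot E_y=1$ for $k\in J_y$, and otherwise $\sigma_k$
and $E_y$ are disjoint.

Let $D\subset X$ be the union of the $\sigma_k$, of the section over $o$,
of the singular fibers and of the fibers over $t=\infty$. It has simple
normal crossings. Let $\cV$ be the pull-back to $X\sm D$ of the dual of
$\cL$. By the theorem of Zariski and van Kampen, the fundamental group of
a general fiber of $t\colon U\to\Aa^1$ maps onto $\pi_1(U)$. Hence $\cV$
is irreducible.

Near $\sigma_k$, let $\cW_k\subset\cV$ be the image of $T-1$, where $T$ is
the monodromy around $\sigma_k$. Let $d_k$ be its rank, so that
$\sum_kd_k=c$. Next let $y$ be a center. Since it lies on a section, the
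projection to $B$ is smooth at $y$. Take a suitable small bidisc around
$y$, and remove the fiber through $y$ and the sections. What remains is a
fiber bundle over a punctured disc, whose fiber is a disc with punctures
indexed by $J_y$. Let $\cW_y\subset\cV$ be the sum of the images of
$\gamma-1$, for $\gamma$ in the fundamental group of this fiber. This
group is normal in the fundamental group of the bundle, so $\cW_y$ is a
local subsystem near $E_y$. The group is generated by one loop around each
puncture. So the rank $w_y$ of $\cW_y$ satisfies
\begin{equation}
w_y\leq a_y:=\sum_{k\in J_y}d_k.
\label{eqwa}
\end{equation}
We have $\cW_k\subset\cW_y$ for $k\in J_y$, and $\cW_{y'}\subset\cW_y$ if
$y'$ lies over $y$, wherever both are defined.

Put $\lambda_y=2$ if $y$ lies over a point of type (b), and $\lambda_y=1$
otherwise. Along $\sigma_k$ take the filtration $1_{\cW_k}$. Along any
other component $E$ of $D$ take
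$\sum_y\lambda_y\,{\rm mult}_E(E_y)\,1_{\cW_y}$. The subsystems occurring
at any one point are nested, so the scalar products expand bilinearly. We
obtain
\begin{align*}
I&=\sum_kd_k\sigma_k^2+2\sum_y\lambda_ya_y-\sum_y\lambda_y^2w_y\\
&=Nc+\sum_y\bigl((2\lambda_y-1)a_y-\lambda_y^2w_y\bigr).
\end{align*}

The terms with $\lambda_y=1$ are non-negative by (\ref{eqwa}). Let $x$ be
of type (a) or (b), and let $b\in B$ be a point over $t(x)$ with
ramification index $e$. Consider the centers $y$ over $(b,x)$ for which
$J_y$ contains all the sections through $(b,x)$. For them $a_y=a_x$. Also
$w_y=w_x$, because the loops in a nearby fiber generate the local
fundamental group of $U$ at $x$, so that $\cW_y$ is the annihilator of
$(j_*\cL)_x$. For type (a), the functions $z_k-z(x)$ concerned vanish to
order at least $e$ at $b$. So there are at least $e$ such centers, each
contributing $a_x-w_x$. For type (b), there are exactly $e/2$ centers over
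$(b,x)$, each contributing $3a_x-4w_x=2(a_x-w_x)$. Summing over $b$ and
$x$, we get $I\geq N(c+S)$.

On the other hand $c_1\cdot H=Nc$, so the Hodge index theorem gives
$c_1^2\leq Nc^2$. Now (\ref{eqcS}) follows from Theorem \ref{thmBG}.
\end{proof}

The next proposition realizes three polar degrees as the three Euler
characteristics in (\ref{eqplane}). The twist by a Kummer sheaf is modeled
on Katz's middle convolution \cite{Ka}.

\begin{pr}\label{prpush}
Assume that $\Lambda$ is algebraically closed. Let $\cF$ be a simple
perverse sheaf on $\PP^3$ with $\delta_1(\cF)>0$ and $\delta_3(\cF)>0$.
Then there is a simple perverse sheaf $\cG$ on $\Aa^2$ such that
\begin{equation}
\chi_c(\Aa^i,\cG)=(-1)^i\delta_{i+1}(\cF)
\label{eqpush}
\end{equation}
for general affine subspaces $\Aa^i\subset\Aa^2$ of dimension $i=0,1,2$.
\end{pr}

\begin{proof}
Choose general homogeneous coordinates $x_0,\dots,x_3$, and let $H_k$ be
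the plane $x_k=0$. Let $\cK$ be a local system of rank $1$ on
${\mathbf G}_m$ with monodromy $\zeta\neq1$. Let $j$ be the inclusion of
the complement of $H_0\cup H_3$, and put
$$
\cF'=j_!\bigl(j^*\cF\otimes(x_3/x_0)^*\cK\bigr).
$$
The two planes and their intersection are transversal to a Whitney
stratification for $\cF$. Since $\zeta\neq1$, we may replace $j_!$ by
$Rj_*$ in this formula. So $\cF'$ is a non-constant simple perverse sheaf.

The point $o=(0:0:0:1)$ is a general point of $H_0$. Let
$\pi\colon\PP^3\sm\{o\}\to\PP^2$ be the projection from $o$, and let
$\cG'$ be the image of $\cF'$ by $R\pi_!$. Let $L\subset\PP^2$ be the line
$x_0=0$, and put $\Aa^2=\PP^2\sm L$. The closure of $\pi^{-1}(\Aa^i)$ is a
general subspace $\PP^{i+1}$, and
$$
\chi_c(\Aa^i,\cG')=\chi_c\bigl(\PP^{i+1}\sm(H_0\cup H_3),\cF\bigr).
$$
So $\cG'$ satisfies (\ref{eqpush}) by Lemma \ref{lmchi}. It remains to
show that the class of $\cG'|_{\Aa^2}$ in the Grothendieck group is the
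class of a simple perverse sheaf.

Identify the dual of $\PP^2$ with the plane $o^\vee\subset(\PP^3)^\vee$
formed by the planes through $o$. Since $\cF'_o=0$, proper base change
gives
$$
R\cG'\simeq R\cF'|_{o^\vee}[-1].
$$
As $\delta_3(\cF)>0$, there is a component $C$ of $CC\cF$ such that
$\PP(C)$ maps onto a surface in $(\PP^3)^\vee$. This surface does not
contain the general point $[H_0]$. Since $C$ is also a component of
$CC\cF'$, the surface lies in the support of $\cF'^\vee$ by Lemma
\ref{lmR}.2. So the projection from $[H_0]$ maps this support onto a
plane. Now $o^\vee$ is a general plane through $[H_0]$. By Lemma
\ref{lmR}.1, the restriction of $\cF'^\vee[-1]$ to $o^\vee\sm\{[H_0]\}$ is
simple.

Thus, in $\bar K(o^\vee)$, the class of $R\cG'$ is the class of one simple
perverse sheaf plus a multiple of the class of the skyscraper sheaf at
$[H_0]$. The skyscraper sheaf corresponds to $\Lambda_L[1]$ under the
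Radon transform. By Lemma \ref{lmR}.2, we obtain
$$
[\cG'|_{\Aa^2}]=[\cG]+m[\Lambda_{\Aa^2}]
$$
for an integer $m$, where $\cG$ is zero or a non-constant simple perverse
sheaf.

On the open set $x_0x_1\neq0$ we have
$\cG'\simeq\cG''\otimes(x_1/x_0)^*\cK$, where $\cG''$ is defined as $\cG'$
with $x_1$ in place of $x_0$. A general line of $H_0$ through $o$ is
transversal to the stratification. Its points $o$ and $x_3=0$ lie in the
open stratum. Hence $\cG''$ is locally constant near a general point of
$L$, and the monodromy around $L$ acts on the cohomology sheaves of $\cG'$
by $\zeta^{-1}$. So on a dense open set they have no constant subquotient,
and $m=0$. Finally, $\cG\neq0$ because its rank is $\delta_1(\cF)$.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{thmmain}}]
Over an algebraic closure of $\Lambda$, the sheaf $\cF$ becomes a direct
sum of conjugate simple perverse sheaves, which have the same
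characteristic cycle. So we may assume that $\Lambda$ is algebraically
closed. By Lemmas \ref{lmchi} and \ref{lmR}.1, if $\delta_k\neq0$ for some
$k<m$, then the restriction $\cF|_{\PP^m}[m-n]$ to a general subspace is
simple, with polar degrees $\delta_0,\dots,\delta_m$.

We prove 2. We may assume $\delta_0>0$, and then $n=2$. Apply Proposition
\ref{prplane} on the complement of a general line. By Lemma \ref{lmchi},
it gives
$\delta_0(\delta_0-\delta_1+\delta_2)\leq(\delta_0-\delta_1)^2$, which is
the required inequality.

We prove (\ref{eqlc}) for $i\geq2$. We may assume that $\delta_{i-1}$ and
$\delta_{i+1}$ are positive. Restrict $\cF$ to a general $\PP^{i+1}$,
apply Lemma \ref{lmR}.2, and restrict to a general $\PP^3$. We get a
simple perverse sheaf whose polar degrees of index $1,2,3$ are
$\delta_{i+1},\delta_i,\delta_{i-1}$. Propositions \ref{prpush} and
\ref{prplane} give (\ref{eqlc}).

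It remains to exclude a gap, that is, indices $a$ and $b\geq a+2$ such
that $\delta_a\delta_b\neq0$ and $\delta_k=0$ for $a<k<b$. A simple
perverse sheaf with $\delta_0>0$ and $\delta_1=0$ is locally constant
outside codimension $2$, hence constant. This excludes $a=0$. If $a\geq1$,
restrict to a general $\PP^b$ and apply Lemma \ref{lmR}.2. We obtain a
simple perverse sheaf $\cF_1$ with $\delta_1(\cF_1)>0$ and
$\delta_2(\cF_1)=0$, and with $\delta_k(\cF_1)>0$ for $k=b+1-a\geq3$. Its
shifted restriction $\cF_2$ to a general plane is simple. The sheaf
$\cF_2^\vee$ is non-constant with $\delta_1(\cF_2^\vee)=0$, so it is
supported at a point. Thus $\cF_2$ is the constant sheaf on a line, up to
a shift. Therefore $\cF_1$ is supported on a hyperplane and its local
system is trivial on a general line there. So $\cF_1$ is the shifted
constant sheaf on a hyperplane, contradicting $\delta_k(\cF_1)>0$.
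\end{proof}

We close with two consequences. Betti numbers are bounded in terms of the
whole characteristic cycle in \cite{SFFK}, and by the rank times a
polynomial in the degree of the ramification divisor in \cite{HT}. For an
irreducible local system, this degree can be replaced by the conductor
divided by the rank. The latter is $r$ times smaller when the rank is $r$
and the local monodromies are pseudo-reflections.

\begin{cor}\label{corBetti}
Let $\cL$ be an irreducible local system of rank $r$ on a dense open
subset of $\PP^n$, $n\geq2$, and let $\cF=j_{!*}\cL[n]$. Let $c$ be the
sum of the ranks of $T-1$, for the local monodromies $T$ of $\cL$ on a
general line. Then, for a general hyperplane $H$ and $1\leq i\leq n$,
\begin{equation}
\dim H^{i-n}(\PP^n\sm H,\cF)\leq\delta_i(\cF)
\leq c\Bigl(\frac cr-1\Bigr)^{i-1}.
\label{eqBetti}
\end{equation}
\end{cor}

\begin{proof}
We have $\delta_0=r$ and $\delta_1=c$. If $c=0$, then $\cF$ is constant.
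Otherwise Theorem \ref{thmmain} shows that
$\delta_2/\delta_1\leq c/r-1$, and that the ratios $\delta_{i+1}/\delta_i$
do not increase until the $\delta_i$ vanish for good. This gives the
second inequality.

For the first, take a general flag of subspaces $\PP^i$ and put
$\Aa^i=\PP^i\sm H$. As in Beilinson's basic lemma \cite[Lemma 3.3]{Be},
the relative cohomology $R\Gamma(\Aa^i,\Aa^{i-1};\cF)$ is concentrated in
degree $i-n$. Indeed, up to the shift $n-i$, it is the cohomology of a
perverse sheaf on the affine variety $\Aa^i$. By transversality it is also
the compactly supported cohomology of a perverse sheaf on the affine
variety $\PP^i\sm\PP^{i-1}$. Its dimension is $\delta_i$ by Lemma
\ref{lmchi}. These groups form a complex computing $H^*(\Aa^n,\cF)$.
\end{proof}

The Gysin sequence then gives
$\dim H^{i-n}(\PP^n,\cF)\leq\delta_i+\delta_{i-2}+\cdots$ for $i\leq n$.
The second inequality in (\ref{eqBetti}) is sharp. Take a general
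projection onto $\PP^n$ of a smooth hypersurface in $\PP^{n+1}$ of degree
$d\geq2$ invertible in $\Lambda$. Let $\cL$ be the complement of the
constant summand in the direct image of $\Lambda$. Then $r=d-1$,
$c=d(d-1)$ and $\delta_i=d(d-1)^i$ for $i\geq1$.

\begin{cor}\label{corp}
For all $n\geq2$ and $d\geq1$, there is an integer $p_0$ with the
following property. Let $k$ be an algebraically closed field of
characteristic $p>p_0$. Let $U\subset\PP^n_k$ be a smooth connected
subscheme defined by the vanishing of some forms of degree $d$ and the
non-vanishing of one more such form. Let $\Lambda$ be a finite field of
characteristic different from $p$, and let $\cL$ be an irreducible locally
constant constructible sheaf on $U$ whose pull-back to every smooth curve
is tame. Then the conclusions of Theorem {\rm\ref{thmmain}} hold for the
intermediate extension of $\cL[\dim U]$.
\end{cor}

Here the characteristic cycle is that of \cite{CC}. The bound $p_0$
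depends neither on the rank nor on $\Lambda$.

\begin{proof}
Lemma \ref{lmchi} holds over $k$ with the same proof, by
\cite[Theorems 7.6 and 7.13]{CC}. The subschemes $U$ are parametrized by a
constructible subset of a scheme of finite type over ${\mathbf Z}$. Use
resolution of singularities and Bertini's theorem in characteristic $0$,
and noetherian induction. Outside finitely many characteristics, this
subset is then covered by the images of finitely many smooth
${\mathbf Z}$-schemes, over each of which the following holds. The family
$U$ is the complement of a relative divisor with simple normal crossings
in a smooth projective family mapping to $\PP^n$. In every geometric
fiber, general linear subspaces are transversal to all the strata.

So for large $p$, the given $U$ lifts to the ring of Witt vectors of $k$,
together with such a compactification. The sheaf $\cL$ is tame along the
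boundary \cite{KeS}. It therefore extends to the lifting, and has the same
monodromy group on the geometric generic fiber
\cite[Expos\'e XIII, Section 2]{SGA1}.

Choose a linear subspace $\PP^i$ over the Witt vectors which is general in
both fibers, and let $j$ be the affine immersion of $U\cap\PP^i$ in
$\PP^i$. By tameness and proper base change, the nearby cycles functor
takes $j_!\cL$ and $Rj_*\cL$ on the generic fiber to $j_!\cL$ and
$Rj_*\cL$ on the closed fiber. It is exact for the perverse $t$-structure
\cite[Corollaire 4.5]{Il}, so it preserves the intermediate extension. In
both fibers, this intermediate extension is, up to a shift, the
restriction to $\PP^i$ of the one on $\PP^n$. By Lemma \ref{lmchi}, the
polar degrees in the two fibers agree. We conclude by applying Theorem
\ref{thmmain} to the geometric generic fiber.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Abe}
T.~Abe, {\em Ramification theory from homotopical point of view, I},
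arXiv:2206.02401.

\bibitem{Be}
A.~Beilinson, {\em On the derived category of perverse sheaves},
Lecture Notes in Math.\ 1289, Springer, 1987, 27--41.

\bibitem{BDDM}
D.~Brotbek, G.~Daskalopoulos, Y.~Deng and C.~Mese,
{\em Pluriharmonic maps into buildings and symmetric differentials},
arXiv:2206.11835.

\bibitem{Br}
J.-L.~Brylinski, {\em Transformations canoniques, dualit\'e projective,
th\'eorie de Lefschetz, transformations de Fourier et sommes
trigonom\'etriques}, Ast\'erisque 140--141 (1986), 3--134.

\bibitem{Co}
C.~Cornut, {\em Filtrations and buildings},
Mem.\ Amer.\ Math.\ Soc.\ 266 (2020).

\bibitem{FL}
W.~Fulton and R.~Lazarsfeld, {\em Connectivity and its applications in
algebraic geometry}, Lecture Notes in Math.\ 862, Springer, 1981, 26--92.

\bibitem{GS}
M.~Gromov and R.~Schoen, {\em Harmonic maps into singular spaces and
$p$-adic superrigidity for lattices in groups of rank one},
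Publ.\ Math.\ IH\'ES 76 (1992), 165--246.

\bibitem{SGA1}
A.~Grothendieck, {\em Rev\^etements \'etales et groupe fondamental}
(SGA 1), Lecture Notes in Math.\ 224, Springer, 1971.

\bibitem{HT}
H.~Hu and J.-B.~Teyssier, {\em Estimates for Betti numbers and relative
Hermite--Minkowski theorem for perverse sheaves}, preprint, 2025.

\bibitem{Huh}
J.~Huh, {\em Milnor numbers of projective hypersurfaces and the chromatic
polynomial of graphs}, J.\ Amer.\ Math.\ Soc.\ 25 (2012), 907--927.

\bibitem{Il}
L.~Illusie, {\em Autour du th\'eor\`eme de monodromie locale},
Ast\'erisque 223 (1994), 9--57.

\bibitem{JZ}
J.~Jost and K.~Zuo, {\em Harmonic maps into Bruhat--Tits buildings and
factorizations of $p$-adically unbounded representations of $\pi_1$ of
algebraic varieties, I}, J.\ Algebraic Geom.\ 9 (2000), 1--42.

\bibitem{KS}
M.~Kashiwara and P.~Schapira, {\em Sheaves on manifolds},
Grundlehren Math.\ Wiss.\ 292, Springer, 1990.

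\bibitem{Ka}
N.~Katz, {\em Rigid local systems}, Ann.\ of Math.\ Studies 139,
Princeton Univ.\ Press, 1996.

\bibitem{KMM}
Y.~Kawamata, K.~Matsuda and K.~Matsuki, {\em Introduction to the minimal
model problem}, Adv.\ Stud.\ Pure Math.\ 10 (1987), 283--360.

\bibitem{KeS}
M.~Kerz and A.~Schmidt, {\em On different notions of tameness in
arithmetic geometry}, Math.\ Ann.\ 346 (2010), 641--668.

\bibitem{Laz}
R.~Lazarsfeld, {\em Positivity in algebraic geometry I}, Springer, 2004.

\bibitem{Mo}
T.~Mochizuki, {\em Kobayashi--Hitchin correspondence for tame harmonic
bundles II}, Geom.\ Topol.\ 13 (2009), 359--455.

\bibitem{CC}
T.~Saito, {\em The characteristic cycle and the singular support of a
constructible sheaf}, Invent.\ Math.\ 207 (2017), 597--695.

\bibitem{prop}
T.~Saito, {\em On the proper push-forward of the characteristic cycle of a
constructible sheaf}, arXiv:1607.03156.

\bibitem{cond}
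T.~Saito, {\em Characteristic cycles and the conductor of direct image},
J.\ Amer.\ Math.\ Soc.\ 34 (2021), 369--410.

\bibitem{SFFK}
W.~Sawin, A.~Forey, J.~Fres\'an and E.~Kowalski,
{\em Quantitative sheaf theory}, J.\ Amer.\ Math.\ Soc.\ 36 (2023),
653--726.

\bibitem{Si}
C.~Simpson, {\em Constructing variations of Hodge structure using
Yang--Mills theory and applications to uniformization},
J.\ Amer.\ Math.\ Soc.\ 1 (1988), 867--918.

\bibitem{UY}
K.~Uhlenbeck and S.-T.~Yau, {\em On the existence of
Hermitian--Yang--Mills connections in stable vector bundles},
Comm.\ Pure Appl.\ Math.\ 39 (1986), S257--S293.

\end{thebibliography}

\end{document}
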